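\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sm}{\mathsf{m}}
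\newcommand{\st}{\mathsf{t}}

\begin{document}

\title[The $N^{1/3}$ law of heat conduction]{The $N^{1/3}$ law of heat conduction for anharmonic chains with momentum exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a chain of $N$ anharmonic springs with random momentum exchanges, placed between two Langevin heat baths, has linear response conductivity $N^{1/3+o(1)}$, provided its sound waves are genuinely nonlinear. The potential, the temperature and the noise are fixed. The exponent is the one predicted from the fluctuations of the stationary KPZ equation. The chain has three conservation laws and is neither solvable nor monotone. The KPZ scaling enters through the averaged free energy of a two-state directed polymer, which is almost conserved by the Burgers dynamics.
\end{abstract}

\maketitle

\section{Main result}

Take $N+1$ particles with momenta $p_0,\dots,p_N$, joined by springs with stretches $r_1,\dots,r_N$ and potential $V$. Neighbors exchange their momenta at rate $\gamma>0$. The two end particles are coupled to Langevin baths at temperature $1$, with friction $\tilde\gamma>0$. The generator is
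\begin{equation}\label{e.L}
\begin{aligned}
L&=\sum_{x=1}^N A_x+\gamma\sum_{x=1}^N(S_x-1)+\tilde\gamma\sum_{b=0,N}(\partial_{p_b}^2-p_b\partial_{p_b}),\\
A_x&=(p_x-p_{x-1})\partial_{r_x}-V'(r_x)(\partial_{p_x}-\partial_{p_{x-1}}),
\end{aligned}
\end{equation}
where $S_x$ exchanges $p_{x-1}$ and $p_x$. Let $\sP$ be the class of smooth functions whose derivatives all grow at most polynomially. We assume
\[
V\in\sP,\qquad \liminf_{|r|\to\infty}V''(r)>0,
\]
which covers the Fermi--Pasta--Ulam--Tsingou potentials. The product measure $\PP$ with marginals proportional to $e^{-p^2/2}$ and $e^{-V(r)}$ is invariant. We write $\EE$ for its expectation and $\la\cdot,\cdot\ra$ for its inner product. The operator $L$ is invertible on centered functions, see the appendix. A chain at temperature $\Theta$, pulled at both ends with a force $\tau$, reduces to \eqref{e.L} with the potential $\Theta^{-1}[V(\sqrt\Theta r)-\tau\sqrt\Theta r]$.

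Raise the temperature of the right bath to $1+\Delta$. To first order in $\Delta$, the stationary Fokker--Planck equation is solved by the density $1+\Delta\tilde\gamma(-L^*)^{-1}(p_N^2-1)$. The left bath absorbs energy at the rate $\tilde\gamma(p_0^2-1)$. The conductivity is $N$ times the mean of this current per unit of $\Delta$:
\begin{equation}\label{e.kappa}
\kappa_N=N\tilde\gamma^2\la p_N^2-1,(-L)^{-1}(p_0^2-1)\ra .
\end{equation}
Set $e=\frac12p^2+V(r)$, $\mathsf b=\mathrm{Cov}(r,e)/\Var\,e$ and $\bar r=r-\EE r-\mathsf b(e-\EE e)$.

\begin{theorem}\label{t.main}
Suppose that
\begin{equation}\label{e.gnl}
\EE\bar r^3+3\mathsf b\,\EE\bar r^2\neq0 .
\end{equation}
Then for every $\varepsilon>0$ there is $C>1$ such that
\[
C^{-1}N^{\frac13-\varepsilon}\leq\kappa_N\leq CN^{\frac13+\varepsilon},\qquad N\geq1 .
\]
\end{theorem}

Condition \eqref{e.gnl} says that sound waves are genuinely nonlinear: at constant entropy, the tension has a nonzero second derivative in the length. This is the ``standard case'' of \cite{spohn}. If $V(r)-\tau r$ has a unique minimizer, at which $V''\neq0$ and $V'''\neq0$, then \eqref{e.gnl} holds at low temperature by Laplace's method. By analyticity it then holds at all temperatures outside a discrete set.

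\subsection{Context}

Bal\'azs, Quastel and Sepp\"al\"ainen \cite{bqs} showed that the stationary KPZ height has variance of order $t^{2/3}$, and that the bulk diffusivity of the stochastic Burgers equation is of order $t^{1/3}$. Gu and Komorowski \cite{gk} derived the variance bound from the directed polymer, using Gaussian integration by parts and convexity. They pointed to non-integrable models as a central remaining problem. Both proofs use a comparison principle and a single conservation law.

Heat conduction is one of the main physical applications of these exponents. The divergence of $\kappa_N$ was found numerically in \cite{llp}. The exponent $1/3$ was predicted in \cite{nr}, and its relation to the stationary KPZ equation was developed in \cite{vb,spohn}. Heuristically, a sound wave with wave number $k$ lives for a time $|k|^{-3/2}$. It crosses the chain if $|k|\leq N^{-2/3}$, so the current is of order $N^{-2/3}$. We refer to \cite{review} for a recent survey, including simulations with momentum exchange.

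The sharp results we know of concern harmonic springs, for which \eqref{e.gnl} fails and the exponent is $1/2$. See \cite{bbo,jko} for the closed chain and \cite{lmp,ko} for the chain with baths. For anharmonic springs with conservative noise, \cite{bbo} bounds the Green--Kubo exponent above by $1/2$. For a related model with exponential interactions, \cite{bg} places it between $1/4$ and $1/2$.

Our proof has three steps. First we compare the chain with three coupled Burgers equations, on polynomials of degree $O(\log N)$. The decomposition by degree and the removal of the hard core follow the approach of \cite{lqsy}; see also \cite{qv} for the transfer of the exponent $1/3$ between exclusion processes. The noise does not act on the stretches, so we need a quantitative form of the ergodicity argument of \cite{ffl}.

Next we construct a polynomial of degree $O(\log N)$ that is almost conserved by the Burgers dynamics. It comes from the free energy of a two-state polymer, the continuum random field Ising chain of \cite{cgh}. The average over an independent Brownian motion, and the wedge of angle $2\pi/3$ that produces the exponent, are taken from the work of Dunlap, Gu and Komorowski \cite{dgk} on the periodic KPZ equation.

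Finally, we use this polynomial in a commutator argument in the spirit of \cite{mourre}. It shows that sound modes are damped at the rate $|k|^{3/2}$ and the heat mode at the rate $|k|^{5/3}$. Interactions between different modes are controlled by a weight of Bourgain's type \cite{bourgain}.

The theorem concerns linear response, and the proof needs $\gamma>0$. We do not remove the factor $N^\varepsilon$.

Sections~\ref{s.burgers}, \ref{s.polymer} and \ref{s.damping} carry out the three steps. The two bounds are deduced in Sections~\ref{s.up} and \ref{s.low}. We take $N$ large, and write $X\prec Y$ if $X\leq C_\varepsilon N^\varepsilon Y$ for every $\varepsilon>0$. All degrees will be $O(\log N)$, so their powers are $\prec1$. So are the numbers of terms in our dyadic sums.

\section{Coupled Burgers equations}\label{s.burgers}

Here we turn the Poisson equation behind \eqref{e.kappa} into an approximate equation on Fock space. We begin with the notation needed to state it.

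Extend $\PP$ to the variables $(r_x,p_x)_{x\in\Z}$ and put $A=\sum_{x\in\Z}A_x$. With $c=(\EE\bar r^2)^{-1/2}$, the two sound modes and the heat mode
\[
\phi^\pm=(p\mp c\bar r)/\sqrt2,\qquad \phi^0=(e-\EE e)/\sqrt{\Var\,e}
\]
are orthonormal. They satisfy $A\phi_x=j_{x-1}-j_x$, where the currents of $r,p,e$ are $-p_x$, $-V'(r_{x+1})$, $-p_xV'(r_{x+1})$.

For small $m\in\R^3$, let $\cE_x(m)$ be the probability density proportional to $e^{\eta(m)\cdot\phi_x}$ under which $\phi_x$ has mean $m$. In the corresponding product state, $j^\alpha$ has mean
\[
c_\alpha m^\alpha+\sum_{\mu,\mu'}G^\alpha_{\mu\mu'}m^\mu m^{\mu'}+O(|m|^3).
\]
Under the tilt $e^{t_0p+t_1r+t_2e}$, the means of $p$ and $V'$ are $t_0/(1-t_2)$ and $t_1/(1-t_2)$. Expanding gives $c_\pm=\pm c$, $c_0=0$ and
\[
G^+_{++}=G^-_{--}=\frac{c^4}{4\sqrt2}(\EE\bar r^3+3\mathsf b\,\EE\bar r^2)\neq0,\qquad G^0_{++}=-G^0_{--}=\frac{c}{2\sqrt{\Var\,e}} .
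\]
The other entries of $G^0$ vanish.

We use the symmetric Fock space over $L^2(\R;\mathbb C^3)$, with vectors $f=(f_n)$ and $\|f\|^2=\sum\|f_n\|^2/n!$. We write $f_{\leq n}$ for the part of degree at most $n$. The arguments of a kernel are called \emph{legs}. Each leg has a species $\alpha_i\in\{+,0,-\}$ and a position $x_i$ or a momentum $k_i$. The annihilation operator $a_\alpha(x)$ fixes one leg at $(x,\alpha)$. The generator of the inviscid Burgers system is
\[
\cA=iT+\cV-\cV^*,\qquad T=\sum_ic_{\alpha_i}k_i,\qquad \cV=\sum_{\alpha,\mu,\mu'}G^\alpha_{\mu\mu'}\int a_\mu^*a_{\mu'}^*\,\partial_xa_\alpha\,dx .
\]
Let $z_\pm=3/2$, $z_0=5/3$, and $\lambda=N^{-C_0}$ with $C_0$ a large constant. Define
\[
\begin{gathered}
W=\lambda+\sum_i(|k_i|^{z_{\alpha_i}}+k_i^2),\qquad\Lambda=W+|T|,\\
\|f\|_\Lambda=\|\Lambda^{1/2}f\|,\qquad\|f\|_1=\big\|(\lambda+\textstyle\sum_ik_i^2)^{1/2}f\big\| .
\end{gathered}
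\]
A \emph{lattice vector} is one whose momenta all lie in $[-\pi,\pi]$. We identify it isometrically with its values at integer points. Then $\|f\|_1^2$ is comparable to $\lambda\|f\|^2+\|\nabla f\|^2$, where $\nabla$ is the discrete gradient.

Let $N'=N+\gamma/\tilde\gamma$ and $\chi(x)=\sqrt{\Var\,e}\,\1_{\{0\leq x<N\}}/N'$ on $\Z$. The linear temperature profile is represented by the lattice vector $\vartheta$ that has a single heat leg and Fourier transform $\hat\chi(k)\1_{\{N^{-2}\leq|k|\leq\pi\}}/(ik)$. Using $|\hat\chi(k)|\leq C\min(1,|Nk|^{-1})$, we find
\begin{equation}\label{e.theta}
\|\vartheta\|_1\leq CN^{-1/2},\quad\|\vartheta\|_\Lambda\leq CN^{-1/3},\quad\vartheta(2N)-\vartheta(-N)\to\sqrt{\Var\,e}.
\end{equation}

\begin{proposition}\label{p.reduce}
Let $\sigma=(\kappa_N/N)^{1/2}$ and $2\leq n_1\leq C\log N$. There is a lattice vector $\tilde g$, with $\tilde g_0=0$ and kernels vanishing at the integer points outside $(-N,2N)^n$, such that $\sg=\tilde g+\vartheta$ satisfies $\|\sg\|_1\prec\sigma$ and
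\begin{equation}\label{e.sigma}
\sigma^2\prec N^{-1/3}(\sigma+\|\sg_{\leq2}\|_\Lambda).
\end{equation}
Moreover, for all $f$ of degree at most $n_1$,
\begin{equation}\label{e.eq}
|\la\sg,\cA f\ra|\prec\sigma\Big(\|f\|_\Lambda+\sum_{b=0,N}\|a_0(b)f\|\Big).
\end{equation}
\end{proposition}

We start from a Green--Kubo formula. The appendix proves the rough bound
\begin{equation}\label{e.rough}
\|u\|\leq N^C\|Lu\|\qquad\text{if }\EE u=0 .
\end{equation}
Let $w=\sum_x\chi(x)j^0_x$ and $g=(-L)^{-1}w$. Put $\theta_x=(x+\gamma/2\tilde\gamma)/N'$ and, in this paragraph, $e_0=p_0^2/2$. Let $H$ and $H'$ be the centered versions of $\sum_{x=0}^N\theta_xe_x$ and $\sum_{x=0}^N(1-\theta_x)e_x$. Direct computation gives
\[
\tilde\gamma(p_N^2-1)=-w-L^*H,\qquad\tilde\gamma(p_0^2-1)=-w-LH' .
\]
Since $\la H,w\ra=0$, substitution in \eqref{e.kappa} yields
\begin{equation}\label{e.gk}
\sigma^2=\la w,g\ra+\frac{\gamma}{2N'} .
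\end{equation}

Write $D(F)=\sum_{x\in\Z}\|S_xF-F\|^2$. Since $\la w,g\ra$ is the Dirichlet form of $g$, the quantities $\|w\|$, $\|\partial_{p_b}g\|$ and $D(g)^{1/2}$ are at most $C\sigma$. For the two bonds leaving the chain we use the Gaussian Poincar\'e inequality.

Each $A_x$ is antisymmetric. For $x\notin[1,N]$, the only nonzero $A_xg$ are $A_0g=-V'(r_0)\partial_{p_0}g$ and $A_{N+1}g=V'(r_{N+1})\partial_{p_N}g$. Hence, for $F\in\sP$ depending on finitely many variables,
\begin{equation}\label{e.weak}
\begin{aligned}
|\la g,AF\ra-\la w,F\ra|&\leq C\sigma\big(D(F)^{1/2}+\mathsf B(F)\big),\\
\mathsf B(F)&=\sum_{b=0,N}\|\partial_{p_b}F\|+\sum_{b=0,N+1}\|\EE_{r_b}[V'(r_b)F]\| .
\end{aligned}
\end{equation}
Call $u\in L^2(\PP)$ \emph{almost invariant} if $\|u\|\leq N^C$, $D(u)\prec1$ and, for all such $F$,
\[
|\la u,AF\ra|\prec\|F\|+D(F)^{1/2}+\sum_{b=0,N}\|\partial_{p_b}F\| .
\]
By \eqref{e.rough} and \eqref{e.weak}, $g/\sigma$ is almost invariant. We will show that such a function is essentially determined by its correlations with the conserved fields.

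Let $\fh=\fh_p\oplus\fh_r$ be a finite dimensional space of centered functions in $\sP$, of $p$ and of $r$ respectively, that contains the $\phi^\alpha$. It is independent of $N$ but otherwise arbitrary, so we may enlarge it finitely many times. Fix orthonormal bases of $\fh_p$ and $\fh_r$. A \emph{monomial} $\sm=\prod_{i=1}^nb_i(x_i)$ is a product of basis functions evaluated at distinct variables; its factors are again called legs. Monomials are orthonormal.

The \emph{kernel} of $u$ is the array $u[b_1(x_1),\dots,b_n(x_n)]=\la u,\sm\ra$. An array is \emph{negligible} if its $\ell^2$ norm is $\prec1$. The norm is taken over all positions and basis functions, with the weight $1/n!$ for $n$ ordered legs. We use three elementary facts.

\smallskip
(F1) Suppose each term in the Hoeffding decomposition of $F_x$ involves at most $n$ variables, one of them within a fixed distance of $x$. Then $\|\sum_xF_x\|^2\leq Cn\sum_x\|F_x\|^2$, because a given set of variables occurs for at most $Cn$ values of $x$. Likewise $D(F)\leq Cn\|F\|^2$ if each term of $F$ involves at most $n$ variables.

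\smallskip
(F2) For $x\in\Z^n$ put $\hat x_i=x_i+4\#\{j:(x_j,j)<(x_i,i)\}$, using the lexicographic order. This map is injective, and the $\hat x_i$ are at least $4$ apart. The extended kernel $\hat u(x)=u(\hat x)$ is defined on all of $\Z^n$. The \emph{exchange gradient} is the array $\la u,\sm'-\sm\ra$, where $\sm'$ comes from $\sm$ by exchanging two neighboring momenta or two neighboring stretches. If it is negligible, then so are $\nabla\hat u$ and, where it is defined, $\hat u-u$.

Indeed, $\hat x$ is reached from $x$ by $O(n^2)$ unit moves, starting with the last leg. Also $\widehat{x+e_i}$ is reached from $\hat x$ by $O(n^2)$ exchanges in a window of length $O(n)$. In both cases $x$ can be recovered from any intermediate configuration and a bounded number of integers of size $O(n^2)$. So Cauchy--Schwarz along the path loses only a power of $n$. The first path also shows that an array on $\Z^n$ is negligible if its gradient and its restriction to $4$-separated configurations are.

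\smallskip
(F3) For an array $v$ on $\Z^n$ and $i\neq j$, we have $\|v\1_{\{x_i=x_j+l\}}\|^2\leq2\|v\|\|\nabla_iv\|$. Under two independent constraints of this type, the norm is $\prec\|\nabla v\|+N^{-C}\|v\|$ for any $C$. The latter follows from $\int_{[-\pi,\pi]^2}(N^{-2C}+|k|^2)^{-1}dk\prec1$.

\smallskip
The first lemma isolates the action of $A$ near one site.

\begin{lemma}\label{l.local}
Let $u$ be almost invariant, $\varphi\in\fh_p$ and $\Xi\in\sP(\R^2)$. Then
\[
\big\la u,\,\sm\,A[\varphi(p_x)\Xi(r_x,r_{x+1})]\big\ra
\]
is negligible, as an array indexed by $x$ and by the monomials $\sm$ that do not involve $p_{x-1},p_x,p_{x+1},r_x,r_{x+1}$.
\end{lemma}

\begin{proof}
Let $\Psi$ range over the monomials in the stretches, and over their products with a factor $\Xi(r_y,r_{y+1})-\EE\Xi$ in two further variables. Put $\delta_z=V'(r_z)-\partial_{r_z}$. For fixed $z$, the families $\{\Psi\}$, $\{V'(r_z)\Psi\}$ and $\{\partial_{r_z}\Psi\}$ satisfy Bessel's inequality with a constant $\prec1$, by (F1). So does $\{\delta_z\Psi\}$, indexed by both $z$ and $\Psi$, because $\delta_z\Psi$ is centered in $r_z$.

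Since $D(u)\prec1$, (F2) applies to the kernels of $u$ in the momenta alone, with values in $L^2$ of the stretches. Write $\hat u[\varphi_1(x_1),\dots,\varphi_n(x_n);\Psi]$ for their pairing with $\Psi$. Changing only the $i$-th leg, define
\[
\begin{aligned}
Y_i(x)={}&\hat u[\dots,\varphi_i'(x_i),\dots;V'(r_{x_i})\Psi]-\hat u[\dots,(p\varphi_i)(x_i),\dots;\partial_{r_{x_i}}\Psi]\\
&+\hat u[\dots,\varphi_i(x_i),p(x_i),\dots;\partial_{r_{x_i}}\Psi].
\end{aligned}
\]
A leg that is not centered is split into its mean and a centered leg. Since $\EE[p\varphi_i]=\EE\varphi_i'$, the two means combine into a pairing with $\delta_{x_i}\Psi$. By the Bessel inequalities, $\nabla_jY_i$ is negligible for $j\neq i$.

Let $F=\Psi\prod_i\varphi_i(p_{x_i})$, with the $x_i$ at least $4$ apart. The array $\la u,AF\ra$ is negligible, by almost invariance, (F1) and duality. Now
\[
AF=\sum_i\big(V'(r_{x_i+1})-V'(r_{x_i})\big)\partial_{p_{x_i}}F+\sum_y(p_y-p_{y-1})\partial_{r_y}F .
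\]
The $i$-th term, together with the terms $y=x_i,x_i+1$, gives $\nabla_iY_i$ after moving momentum legs by a bounded distance. There are $O(\log N)$ other nonzero terms, and each is an exchange gradient in the momenta. So $Y=\sum_i\nabla_iY_i$ is negligible on $4$-separated configurations.

Let $Q=\max_i\|\nabla_iY_i\|$. If two legs are closer than $4$, one of them, say $j$, differs from $i$. Apply (F3) to $\nabla_iY_i$ in the variable $x_j$. As $\nabla_j\nabla_iY_i$ is negligible, this gives $\|Y\|\prec1+Q^{1/2}$.

Pass to Fourier variables, where $\nabla_i$ becomes $d_i=e^{\mathrm ik_i}-1$. If $|d_j|\geq|d_i|$ for some $j\neq i$, then $|d_iY_i|\leq|d_jY_i|$. Otherwise $|d_iY_i|\leq|Y|+\sum_{j\neq i}|d_iY_j|$. Thus $Q\prec1+Q^{1/2}$, and $Q\prec1$.

Finally, take $\varphi_1=\varphi$ and $x_1=y=x$, and split $\Xi$ into its mean and its centered part. Then $\nabla_1Y_1$ gives the array in the statement, up to a negligible error.
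\end{proof}

\begin{lemma}\label{l.exchange}
The exchange gradient of an almost invariant $u$ is negligible.
\end{lemma}

\begin{proof}
Only exchanges of stretches need an argument. For antisymmetric $\Phi\in\sP(\R^2)$, let $\cG(\Phi)$ be the norm of the array $\la u,\sm\,\Phi(r_x,r_{x+1})\ra$, where $\sm$ does not involve $r_x,r_{x+1}$. It suffices to prove $\cG(\Phi)\prec1$.

Write $r_0=s-y$, $r_1=s+y$ and $\mathsf V(y)=V(s+y)+V(s-y)$. For fixed $s$ set
\[
\Xi(y)=\int_0^\infty\Phi(y+t)e^{\mathsf V(y)-\mathsf V(y+t)}dt .
\]
Since $\Phi$ is odd in $y$, $\Xi$ is even. For $y,t\geq0$ we have $\mathsf V(y+t)-\mathsf V(y)\geq t^2/C-C$, so $\Xi\in\sP$. Moreover $(\delta_1-\delta_0)\Xi=\Phi$, and $\Phi_1=\partial_y\Xi$ is antisymmetric. Therefore
\[
A[p_0\Xi]=\Phi+(1-p_0^2+p_0p_1)\Phi_1+p_0(p_1-p_{-1})\partial_{r_0}\Xi .
\]
The left side gives a negligible array by Lemma~\ref{l.local}. So does the last term, because $D(u)\prec1$.

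In the middle term, a centered momentum leg sits next to $\Phi_1$. Applying (F2) in the momenta and (F3) in the position of that leg, we see that its contribution is $\prec1+\cG(\Phi_1)^{1/2}$. In the same way, the monomials $\sm$ that involve $p_{x-1}$, $p_x$ or $p_{x+1}$ contribute $\prec1+\cG(\Phi)^{1/2}$ to $\cG(\Phi)$. Hence
\[
\cG(\Phi)\prec1+\cG(\Phi_1)^{1/2},
\]
with two more legs allowed on the right. Iterating $j$ times and using $\|u\|\leq N^C$, we get $\cG(\Phi)\prec N^{C2^{-j}}$ for every fixed $j$.
\end{proof}

A kernel is called \emph{pure} if all its legs are among the $\phi^\alpha$.

\begin{lemma}\label{l.rigid}
Let $u$ be almost invariant. Suppose its pure kernels with at most $n+1$ legs, at distinct sites, are negligible. Then all its kernels with at most $n$ legs are negligible.
\end{lemma}

\begin{proof}
For centered $\varphi(p)$ and $\psi(r)$, write $\delta\varphi=p\varphi-\varphi'$ and $\delta\psi=V'\psi-\psi'$. The function $A[\varphi(p_0)\psi(r_0)]$ equals
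\begin{equation}\label{e.oneleg}
\EE[\psi']\,\delta\varphi(p_0)-\EE[\varphi']\,\delta\psi(r_0)
\end{equation}
plus terms with two or three legs.

Let $b\in\fh$ be orthogonal to the $\phi^\alpha$. Integrating as in the previous proof, we write $b=\delta\varphi+\delta\psi$ with $\varphi,\psi\in\sP$. Orthogonality to $p,r,e$ means that $\varphi$ and $\psi$ are centered and $\EE\varphi'+\EE\psi'=0$. So $b$ is a linear combination of the expressions \eqref{e.oneleg} for the pairs $(\varphi,r-\EE r)$, $(p,\psi)$ and $(p,r-\EE r)$.

By Lemma~\ref{l.exchange}, (F2) and (F3), terms with three nearby legs are negligible. Lemma~\ref{l.local} therefore gives
\begin{equation}\label{e.bg}
\hat u[b(x_1),\dots]=\sum_l\hat u[b_l'(x_1),b_l''(x_1),\dots]+\text{negligible},
\end{equation}
with a finite sum. This holds on separated configurations, and hence everywhere by (F2).

Up to a factor $n$, a kernel is bounded by its pure part and by the parts in which one specified leg is orthogonal to the $\phi^\alpha$. Apply \eqref{e.bg} to that leg, which leaves a kernel with one coincidence. Its pure part is negligible. To the other parts apply \eqref{e.bg} again. This produces two coincidences, which are negligible by (F3).
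\end{proof}

We next embed Fock space in $L^2(\PP)$. Call a lattice vector \emph{sparse} if $f_n(x)=0$ whenever $x\in\Z^n$ has at most $n-2$ distinct coordinates. For $m=(m_x)_{x\in\Z}$, expand the local equilibrium density in a Taylor series,
\[
\cE(m)=\prod_x\cE_x(m_x)=\sum_n\frac1{n!}\cE^{(n)}\cdot m^{\otimes n},
\]
and set $\iota f=\sum_n\cE^{(n)}\cdot f_n/n!$ for sparse $f$. The Taylor coefficients of $\cE_x$ of order at least two are orthogonal to $1$ and to $\phi_x$. Hence the pure kernels of $\iota f$ at distinct sites are those of $f$. Let $w_0$ be the image of the vacuum under $\sum_\mu G^0_{\mu\mu}\int\chi(x)a_\mu^*(x)^2dx$.

\begin{lemma}\label{l.embed}
For sparse $f,f'$ of degree $O(\log N)$, we have $\|\iota f\|\leq C\|f\|$ and
\begin{align}
\|A\iota f\|+D(\iota f)^{1/2}&\prec\|f\|_1,\label{e.em1}\\
\mathsf B(\iota f)&\prec\|f\|_1+\textstyle\sum_\alpha\sum_{b=0,N}\|a_\alpha(b)f\|,\label{e.em2}\\
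|\la\iota f',A\iota f\ra-\la f',\cA f\ra|&\prec\|f'\|_1\|f\|_1,\label{e.em3}\\
|\la w,\iota f\ra-\la w_0,f\ra|&\prec N^{-1/2}\|f\|_1.\label{e.em4}
\end{align}
\end{lemma}

\begin{proof}
By density we may assume finite supports. Terms of $\iota f$ with different occupation numbers are orthogonal, and at most one site is doubly occupied. This gives the first bound. It also gives \eqref{e.em2}, since only terms with a leg at $0$, $N$ or $N+1$ contribute to $\mathsf B$. Next,
\[
A\cE(m)=\cE(m)\sum_x\big(\eta(m_{x+1})-\eta(m_x)\big)\cdot j_x .
\]
As $\EE A\cE(m)=0$, we may subtract from each $j_x$ its mean under $\cE(m)$. The $x$-th term is then centered in the variables at $x,x+1$. It can be written with a factor $m_{x+1}-m_x$, and only its coefficients of order at most three in $(m_x,m_{x+1})$ act on sparse vectors. So (F1) gives $\|A\iota f\|\prec\|\nabla f\|$. The same reasoning applies to $(S_{x+1}-1)\cE(m)$, which vanishes when $m_x=m_{x+1}$. This proves \eqref{e.em1}.

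For \eqref{e.em3}, write
\[
\la\cE(m'),A\cE(m)\ra=e^{m'\cdot m}\,e^{\sum_x\mathsf K(m_x',m_x)}\,\mathsf A(m',m).
\]
Here $\mathsf K=O(|m'|^2|m|^2)$. The factor $\mathsf A$ is the sum of $(\eta(m_{x+1})-\eta(m_x))\cdot j_x$, averaged in the state with parameters $\eta(m)+\eta(m')$. It is antisymmetric in $(m,m')$, because $A$ is. Thus $\iota^*A\iota$ is the normal ordered operator with symbol $e^{\sum\mathsf K}\mathsf A$. Only finitely many of its terms act between sparse vectors. They are the parts $\mathsf A_{ij}$ of bidegree $(i,j)$ with $1\leq i,j\leq3$, possibly multiplied once by the $(2,2)$ part of $\sum\mathsf K$.

Restrict $f'$ and $f$ to dyadic pieces on which $(\lambda+\sum k^2)^{1/2}$ is of order $P'$ and $P$. The Fourier multiplier of $\mathsf A_{ij}$ is $O(P)$, because of the explicit gradient. By antisymmetry it is also $O(P')$. Cauchy--Schwarz at fixed total momentum shows that the norm of $\mathsf A_{ij}$ is
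\[
\prec\min(P,P')\,(P')^{(i-1)/2}P^{(j-1)/2}.
\]
This is $\prec PP'$ when $i+j\geq4$. A factor $\mathsf K$ contributes another $(PP')^{1/2}$, so those terms are $\prec PP'$ too.

The multiplier of $\mathsf A_{11}$ is $ic_\alpha k+O(k^2)$. That of $\mathsf A_{21}$ is $ikG^\alpha_{\mu\mu'}+O(PP')$. Its part in which momentum is conserved only modulo $2\pi$ has $P'\geq1$, so there the multiplier is also $O(PP')$. The term $\mathsf A_{12}$ follows by antisymmetry. This proves \eqref{e.em3}.

Lastly, $\la w,\cE(m)\ra$ is $\sum_x\chi(x)$ times the mean of $j_x^0$. That mean equals $\sum_\mu G^0_{\mu\mu}(m_x^\mu)^2$, plus a quadratic term with a gradient, plus terms of order at least three. Now (F3) and $\|\chi\|\leq CN^{-1/2}$ give \eqref{e.em4}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.reduce}]
Symmetrize the pure kernels $\hat g$ with at most $n_1+2$ legs, and set them to zero on configurations with two or more coincidences. This defines a sparse vector $\tilde g$ with the required support. Lemma~\ref{l.exchange}, (F2), (F3) and \eqref{e.rough} give $\|\tilde g\|_1\prec\sigma$ if $C_0$ is large. Hence $\|\sg\|_1\prec\sigma$, by \eqref{e.theta} and \eqref{e.gk}.

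By \eqref{e.em1}, $(g-\iota\tilde g)/\sigma$ is almost invariant, and Lemma~\ref{l.rigid} applies to it. For sparse $f$, both $A\iota f$ and $w$ lie in the span of the monomials with at most $n_1+1$ legs from a fixed $\fh$. So Lemma~\ref{l.embed} gives
\[
|\la g,A\iota f\ra-\la\tilde g,\cA f\ra|\prec\sigma\|f\|_1,\qquad|\la w,g\ra-\la w_0,\tilde g\ra|\prec\sigma N^{-1/2}.
\]
Integrating over the relative momentum of the two legs,
\[
\|\Lambda^{-1/2}w_0\|^2\leq C\int|\hat\chi(k)|^2|k|^{-1/3}dk\leq CN^{-2/3}.
\]
Together with \eqref{e.gk}, this proves \eqref{e.sigma}.

The same integral over $|k|\leq N^{-2}$ gives $\|\Lambda^{-1/2}(w_0-\cA\vartheta)\|\leq C\sigma$. Also $\|a_\pm(b)f\|\prec\|f\|_\Lambda$, since $\int(\lambda+k^2+|ck+t|)^{-1}dk\prec1$ uniformly in $t$. Taking $F=\iota f$ in \eqref{e.weak} now proves \eqref{e.eq} for sparse $f$.

For general $f$, restrict the momenta to $[-\pi,\pi]$ and then delete the configurations with two or more coincidences. By (F3), the discarded part $f^\flat$ satisfies $\|(1+\sum k^2)^{1/2}f^\flat\|\prec\|f\|_1$. This norm controls the traces of $f^\flat$. It also gives $|\la\cA\sg,f^\flat\ra|\prec\sigma\|f\|_1$, because $\|(1+\sum k^2)^{-1/2}\cA\sg\|\prec\|\sg\|_1$ for a lattice vector.
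\end{proof}

\section{A two-state directed polymer}\label{s.polymer}

This section constructs the almost conserved quantity. There is now a single species, and the Burgers generator is
\[
\cB=\int\big(a^*(x)^2\,\partial_xa(x)-\partial_xa^*(x)\,a(x)^2\big)dx .
\]
Fix $\delta>0$. Let $N^{\delta/2}\leq R\leq N$, $N^\delta\leq\beta\leq N$ and $I=[-R-1,R+1]$.

\begin{proposition}\label{p.xi}
For every $C_1$ there are $n_0=O(\log N)$ and vectors $\xi$, $d(x)$, $d_\pm(x)$, $x\in I$, with the following properties. Their kernels have degrees in $[1,n_0]$ and are supported in $I$ in each variable.

(i) We have
\[
\textstyle\la\xi,(1+\sum_i|k_i|^{3/2})\xi\ra\prec R,\qquad\la\xi,\sum_ik_i^2\,\xi\ra+\int_I\|d(x)\|^2dx\prec\beta R .
\]

(ii) We have $\xi_2(x,x)\geq0$ and $\int\xi_2(x,x)dx\geq R/C$.

(iii) The kernels of $d_+$, and those of $d_-$, are supported in an interval of length $\prec1$. Also $\sup_q\|\int e^{iqx}d_\pm(x)dx\|\prec1$.

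(iv) The part of $\cB\xi$ of degree at least two is
\[
\beta^{-1}\int_I\partial_xa^*(x)d(x)dx+\int_Ia^*(x)\big(d_+(x)+d_-(x)\big)dx
\]
plus a bounded number of remainders $\int_Ia^*(x)^j\epsilon(x)\pi(dx)$, $j=1,2$. Here $\pi$ is a measure, $\epsilon(x)$ has degrees and support as above, and $\int\|\epsilon\|d\pi\leq N^{-C_1}$.
\end{proposition}

Let $U$ be smooth and even on $I$, and nondecreasing in $|x|$. We require $U=1$ on $[-R,R]$, $U(R+1)=\log^2N$ and $|U'|\leq2\log^2N$. For a continuous function $s$, put $s_\pm=\pm s-U$ and
\[
Z(s)=\sum_{l\geq0}\int_{x_1<\dots<x_{2l}\text{ in }I}\ \prod_{i=1}^le^{\beta s_-(x_{2i-1})+\beta s_+(x_{2i})}dx,\qquad\Phi=\beta^{-1}\log Z .
\]
This is the partition function of a path with two states, which jumps at the points $x_i$. Let $\rho_+$ and $\rho_-$ be the quenched densities of the even and the odd points, and $\rho=\rho_++\rho_-$. The derivative of $\Phi$ with respect to the increment $ds(x)$ is
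\[
\D_x\Phi=\int_x^\infty(\rho_+-\rho_-)\in[0,1].
\]
It vanishes outside $I$, and $\D_x^2\Phi=\beta\D_x\Phi(1-\D_x\Phi)\geq0$.

Take $s=B+B'$, with $B,B'$ independent standard Brownian motions, and let $\EE'$ average over $B'$. We identify functions of $B$ with their chaos expansions. The vector $\xi$ will be a truncation of $\EE'\Phi$. The following identity expresses the fact that $\Phi$ is nearly invariant under reparametrizations of $s$.

\begin{lemma}\label{l.identity}
In each degree, as distributions,
\[
\cB\,\EE'\Phi=\int_I\big(\beta^{-1}\partial_xa^*-U'a^*\big)(x)\,\EE'\rho(x)dx-\beta^{-1}\big[a^*(x)\EE'\rho(x)\big]_{-R-1}^{R+1}.
\]
\end{lemma}

\begin{proof}
Let $m\in C_c^\infty(\R)$ and $s_m=s+\int_0^\cdot m$. The generating function of the kernels of $\EE'\Phi$ is $\EE\Phi(s_m)$. On generating functions, $a^*(x)$ multiplies by $m(x)$ and $a(x)$ differentiates in $m(x)$.

Let $\varphi_t$ be the flow of the vector field $m$. We differentiate $\EE\Phi(s_m\circ\varphi_t)$ at $t=0$ in two ways. The drift of $s_m\circ\varphi_t$ changes at the rate $(m^2)'$, and its variance density $2\varphi_t'$ changes at the rate $2m'$. By Gaussian integration by parts, the derivative is
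\[
\int(m^2)'\,\EE\D_x\Phi(s_m)dx+\int m'\,\EE\D_x^2\Phi(s_m)dx .
\]
This is the generating function of $-\cB\,\EE'\Phi$. On the other hand, the substitution $y_i=\varphi_t(x_i)$ in $Z$ shows that the derivative is
\[
\int_I(mU'-\beta^{-1}m')\,\EE\rho(x;s_m)dx+\beta^{-1}\big[m(x)\EE\rho(x;s_m)\big]_{-R-1}^{R+1}.
\]
It remains to compare coefficients.
\end{proof}

Write $O(N^{-\infty})$ for a quantity smaller than every power of $N$.

\begin{lemma}\label{l.rho}
(a) For an interval $J\subset I$ of length $1/Q$, with $1\leq Q\leq\beta^2$, we have $\|\EE'\int_J\rho\|^2\prec Q^{-3/2}$. Also $\|\EE'\rho(x)\|^2\prec\beta$.

(b) We have $\|\rho(x)\|\leq N^C$ on $I$, and $\|\rho(\pm(R+1))\|=O(N^{-\infty})$.

(c) For $x\in\pm[R,R+1]$, we have $\|\rho(x)-\rho^{\rm loc}(x)\|=O(N^{-\infty})$, where $\rho^{\rm loc}$ is the density for the polymer confined to $\pm[R-\log^3N,R+1]$.
\end{lemma}

\begin{proof}
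Outside an event of probability $O(N^{-\infty})$, we have
\[
|s(x)-s(y)|\leq|x-y|^{1/2}\log N+\beta^{-1}\qquad\text{on }I,
\]
and $s$ oscillates by at least $4$ on each of $J_\pm=\pm[R-\log^3N,R]$. We first work on this good event. Put $\ell=\log^{-5}N$.

Deleting two consecutive points $x<y$ shows that their joint density is at most $\exp\beta(|s(x)-s(y)|-U(x)-U(y))$. This is at most $e^{-\beta}$ if $|x-y|\leq\ell$. A point with no other point within distance $\ell$ can be moved anywhere within that distance. Hence
\begin{equation}\label{e.rho}
\rho_\pm(x)\leq e^{-\beta}+\Big(\int_{I\cap[x-\ell,x+\ell]}e^{\beta(s_\pm(y)-s_\pm(x))}dy\Big)^{-1}.
\end{equation}
In particular $\rho\prec\beta^2$. The bound on close pairs also gives $\int_J\rho\prec1$ for $|J|\leq1$.

Consider a point at $x\geq R+1-\ell$. If its predecessor lies in $[R-1,x]$, delete both. Otherwise move the point to $[R-1,R]$. Either operation multiplies the weight by at least $e^{(\beta/2)\log^2N}$. Thus $\rho(x)\leq e^{-\beta}$, and the same holds at the left end.

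Off the good event, repeat the proof of \eqref{e.rho} with the largest $\ell\leq\beta^{-2}$ over which $s_\pm$ vary by at most $1/\beta$. This bounds $\rho$ by $C/\ell$, whose moments are polynomial in $N$. So the bad event can be ignored, and (b) follows.

For (a), we may assume that $Q\geq\log^{20}N$ and that the center $x$ of $J$ satisfies $|x|\leq R+1-\ell/2$. By \eqref{e.rho}, $\rho_\pm=O(N^{-\infty})$ on $J$ unless
\begin{equation}\label{e.max}
s_\pm(y)-s_\pm(x)\leq Q^{-1/2}\log^3N\qquad\text{for all }|y-x|\leq\ell/4 .
\end{equation}
The second moment of the conditional probability of \eqref{e.max} given $B$ is the probability that it holds for both $B+B'$ and $B+B''$, with $B''$ a third independent copy. The drift $U$ has bounded Cameron--Martin norm on this window. By H\"older's inequality, removing it costs a factor $\prec1$.

The two Brownian motions have correlation $1/2$. So on each side of $x$, a planar Brownian motion must stay in a wedge of opening $2\pi/3$. If it starts at distance $y$ from the apex of a wedge of opening $\theta$, it stays there up to time $t$ with probability at most $C(y^2/t)^{\pi/2\theta}$, see \cite{spitzer}. Each side therefore contributes a factor $\prec Q^{-3/4}$. This proves the first bound. The second follows by taking $Q=\beta^2$ and using $\rho\prec\beta^2$.

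For (c), note that $Z$ is the $(1,1)$ entry of the ordered exponential of the matrix with zero diagonal and off-diagonal entries $e^{\beta s_\mp}$. The factor $\mathsf T$ coming from $J_+$ has positive entries and determinant one. On the good event,
\[
\mathsf T_{12}\mathsf T_{21}\geq\int_{J_+}e^{\beta s_-}\int_{J_+}e^{\beta s_+}\geq e^\beta .
\]
So the rows of $\mathsf T$ are proportional up to factors $1+O(e^{-\beta})$. Hence $\rho=(1+O(e^{-\beta}))\rho^{\rm loc}$ on $[R,R+1]$. The left end is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.xi}]
Let $\xi$ be the part of $\EE'\Phi$ with degrees in $[1,n_0]$. Let $d$ and $d_\pm$ be the parts with degrees in $[1,n_0-2]$ of $\EE'\rho$ and $-\1_{\pm[R,R+1]}U'\EE'\rho^{\rm loc}$. Lemma~\ref{l.rho} gives (iii).

For any $F$, the $j$-th chaos of $\EE'F(s)$ has norm at most $2^{-j/2}\|F(s)\|$. The components of $\cB\xi$ of degree at least $n_0$ are $\int a^{*2}\partial_xa\,(\xi_{n_0-1}+\xi_{n_0})dx$. They are remainders if $n_0/\log N$ is large. The lower components are given by Lemma~\ref{l.identity}, and parts (b) and (c) of Lemma~\ref{l.rho} complete (iv).

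The Gaussian Poincar\'e inequality gives $\|\xi\|^2\leq CR$. Since $\partial_xa(x)\EE'\Phi=-\EE'(\rho_+-\rho_-)(x)$, Lemma~\ref{l.rho}(a) gives the second bound in (i). Averaging the last identity over intervals $J$ of length $1/Q$, for $1\leq Q\leq\beta^2$, gives
\[
\Big\la\xi,\sum_ik_i^2\1_{\{|k_i|\leq Q\}}\xi\Big\ra\leq CQ\sum_J\Big\|\EE'\int_J\rho\Big\|^2\prec RQ^{1/2},
\]
where the sum is over a partition of $I$. Each dyadic range of $|k_i|\leq\beta^2$ thus contributes $\prec R$ to the first quantity in (i). The range $|k_i|>\beta^2$ is covered by the second bound.

Finally, Gaussian integration by parts and the convexity of $t\mapsto\Phi(ts)$ give
\[
2\int\xi_2(x,x)dx=2\int\EE\D_x^2\Phi\,dx=\partial_t\EE\Phi(ts)\big|_{t=1}\geq\EE\Phi(s)-\Phi(0).
\]
We have $\Phi(0)\leq1$. By Jensen's inequality, $Z\geq\prod_j(1+e^{\beta(Y_j-2)})$, where the product is over $[2j,2j+2]\subset[-R,R]$ and $Y_j=\int_{2j+1}^{2j+2}s-\int_{2j}^{2j+1}s$. So $\EE\Phi(s)\geq\sum_j\EE(Y_j-2)_+\geq R/C$, which proves (ii).
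\end{proof}

\section{Damping of the normal modes}\label{s.damping}

We now improve the diffusive bound $\|\sg\|_1\prec\sigma$ to a bound in the norm $\|\cdot\|_\Lambda$. Fix a small $\delta>0$ and set
\[
M=N^\delta,\qquad M_1=M^{1/5},\qquad R=M^{3/4},\qquad\Lambda_0=N^{-5/3}/M_1 .
\]

\begin{proposition}\label{p.damp}
If $n_1/\log N$ is a large enough constant, then
\[
\|\sg_{\leq2}\|_\Lambda\prec M^{21}\sigma+M^{-1/50}N^{-1/3}.
\]
\end{proposition}

Let $n_0$ come from Proposition~\ref{p.xi}, with $C_1$ much larger than $C_0$. In the lemmas below, $n+n_0\leq n_1$, $n'=n+n_0+1$ and $X=\|\sg_{\leq n'}\|_\Lambda$. Test vectors $f$ have degree less than $n'$.

A term of $\cV$ or $\cV^*$, called a \emph{vertex} $\alpha\leftrightarrow\mu\mu'$, trades one leg of momentum $k$ for two legs of momenta $q$ and $k-q$. Let $T_1$ and $T_2$ be the values of $T$ on the side with one and with two participating legs. Put
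\[
\begin{gathered}
\Lambda_1=|T_1|+|k|^{z_\alpha},\qquad\Lambda_2=\lambda+|T_2|+|q|^{z_\mu}+|k-q|^{z_{\mu'}},\\
\Gamma^2=\frac{k^2}{\Lambda_1}\int\frac{dq}{\Lambda_2}.
\end{gathered}
\]
Each $\Lambda_i$ is at most the value of $\Lambda$ on its side. By Cauchy--Schwarz, the matrix element of the vertex between $f^{(1)}$ and $f^{(2)}$ is
\begin{equation}\label{e.cs}
\prec(\sup\Gamma)\,\|\Lambda_1^{1/2}f^{(1)}\|\,\|\Lambda_2^{1/2}f^{(2)}\| .
\end{equation}
Since $\sg$ is a lattice vector, only $|k|\leq2\pi$ occurs. We call \emph{marginal} the vertices $\pm\leftrightarrow\pm\pm$, and the part of $0\leftrightarrow\pm\pm$ on which $|T_1|<c|k|/2$. On that part $|T_2|\geq c|k|/2$.

\begin{lemma}\label{l.vertex}
(a) The other vertices contribute $\prec(M^{20}\sigma+M^{-1}X)\|f\|_\Lambda$ to $\la\sg,\cA f\ra$.

(b) Marginal vertices satisfy $\Gamma\leq C$ and $k^2\leq C\Lambda_1\Lambda_2^{1/3}$. If $f$ is supported in $\{|T|\geq M_1W\}$, they contribute $\prec M_1^{-1/3}X\|f\|_\Lambda$.

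(c) For every $f$, $|\la\sg,\cA f\ra|\prec X\|f\|_\Lambda$.
\end{lemma}

\begin{proof}
If $\mu\neq\mu'$, then $T_2$ is affine in $q$ with nonzero slope. So $\int dq/\Lambda_2\prec1$ and $\Gamma^2\prec|k|^{1/3}$. If $\mu=\mu'$, then $T_2$ does not depend on $q$, and
\begin{equation}\label{e.Gamma}
\Gamma^2\leq Ck^2\,(|T_1|+|k|^{z_\alpha})^{-1}(|T_2|+|k|^{z_\mu})^{1/z_\mu-1}.
\end{equation}
This is bounded for $\pm\leftrightarrow\pm\pm$, and the vertex $0\leftrightarrow00$ is absent. If $\alpha\neq\mu$, then $|T_1-T_2|\geq c|k|$, and \eqref{e.Gamma} is bounded by a constant times the following power of $|k|$:
\[
\begin{array}{c|ccc}
&\pm\leftrightarrow\mp\mp&\pm\leftrightarrow00&0\leftrightarrow\pm\pm\\\hline
|T_1|\geq c|k|/2&1/2&1/3&1/2\\
|T_2|\geq c|k|/2&1/6&1/10&0
\end{array}
\]
This gives (c) and the first claim of (b).

For the vertices in (a), $\Gamma\prec|k|^{1/20}$, so $\Gamma\prec M^{-1}$ when $|k|\leq M^{-20}$. For larger $|k|$, the relevant part of $\sg$ has a leg of momentum at least $M^{-20}/2$. Its $\Lambda$-norm is then $\prec M^{20}\|\sg\|_1$.

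Suppose finally that $|T|\geq M_1W$ on the support of $f$. If $f$ is on the side with one leg, then $\Lambda_1\geq M_1|k|^{z_\alpha}$, and $\Gamma^2$ gains a factor $M_1^{-1}$. Otherwise $|q|\leq(|T_2|/M_1)^{2/3}$, and the integral over $q$ gains a factor $M_1^{-2/3}$.
\end{proof}

The traces of heat legs in \eqref{e.eq} account for the energy supplied by the baths. They are not bounded by $\|f\|_\Lambda$. We replace them by
\[
\st(f)=\sum_{b=0,N}\|\bar\Lambda^{1/5}a_0(b)f\|,\qquad\bar\Lambda=\Lambda+N^{-5/3}.
\]
Removing a heat leg does not increase $\Lambda$. So if all heat legs of $f$ satisfy $|k|^{5/3}\leq\nu$, then
\begin{equation}\label{e.trace}
\st(f)\prec\nu^{3/10}\|\bar\Lambda^{1/5}f\| .
\end{equation}

\begin{lemma}\label{l.boundary}
We have $|\la\sg,\cA f\ra|\prec\sigma\|f\|_\Lambda+(\sigma+X)\st(f)$.
\end{lemma}

\begin{proof}
Fix $\varphi\in C_c^\infty(-1,1)$ with $\varphi(0)=1$, and let $\ell$ be a large power of $\log N$. For a pair $F=(F_0,F_N)$, put $|F|=\sum_b\|\bar\Lambda^{1/5}F_b\|$ and
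\[
\mathsf RF=\sum_{b=0,N}\ \sum_{\text{dyadic }\omega\leq1}\int\varphi\big(\ell\omega^{3/5}(x-b)\big)a_0^*(x)dx\ \1_{\{\omega/2<\bar\Lambda\leq\omega\}}F_b .
\]
By scaling, $\|\mathsf RF\|_\Lambda\prec|F|$. Only $\omega\geq N^{-5/3}$ occurs, so each bump vanishes at the opposite end of the chain. Hence
\[
a_0(b)\mathsf RF=\1_{\{\bar\Lambda\leq1\}}F_b-F_b',
\]
where $-F'$ collects the terms in which $a_0(b)$ removes a leg of $F$.

In such a term, the bump has norm $C\ell^{-1/2}\omega^{-3/10}$. The trace costs $\omega^{3/10}$, and the weight $\bar\Lambda^{1/5}$ costs $(\ell^2\omega)^{1/5}$, up to powers of $\log N$. So
\[
|F'|\leq(\log N)^C\ell^{-1/10}|F|\leq|F|/2 .
\]
Start with $F_b=a_0(b)f$ and sum the series $f^\sharp=\mathsf R(F+F'+F''+\cdots)$. Then $\|f^\sharp\|_\Lambda\prec\st(f)$. The heat traces of $f-f^\sharp$ are supported in $\{\bar\Lambda>1\}$, and have total norm at most $2\st(f)$. Apply \eqref{e.eq} to $f-f^\sharp$ and Lemma~\ref{l.vertex}(c) to $f^\sharp$.
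\end{proof}

Where transport dominates, $\sg$ itself provides the test vector.

\begin{lemma}\label{l.nonres}
We have $\|\1_{\{|T|\geq M_1W,\,\Lambda\geq\Lambda_0\}}\sg_{\leq n}\|_\Lambda\prec M^{20}\sigma+M^{-1/50}X$.
\end{lemma}

\begin{proof}
Restrict this vector further to $\omega/2<\Lambda\leq\omega$, multiply it by $\operatorname{sgn}T$, and call the result $f$. Then $\|f\|_\Lambda^2\leq2\la\sg,Tf\ra$. By \eqref{e.trace},
\[
\st(f)\prec(\omega/M_1)^{3/10}(M_1\omega)^{1/5}\|f\|\prec M_1^{-1/10}\|f\|_\Lambda .
\]
Write $iT=\cA-(\cV-\cV^*)$, apply Lemmas~\ref{l.vertex} and \ref{l.boundary}, and sum over dyadic $\omega$.
\end{proof}

In the remaining region we use the polymer. We replace one leg of $\sg$ by a copy of $\xi$ living at a higher frequency. Since $\xi$ is almost conserved, the main effect of $\cA$ is to turn it back into that leg.

\begin{lemma}\label{l.res}
We have $\|\1_{\{|T|<M_1W,\,\Lambda\geq\Lambda_0\}}\sg_{\leq n}\|_\Lambda\prec M^{21}\sigma+M^{-1/10}X$.
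\end{lemma}

\begin{proof}
Let $\sg^\nu$ be the restriction of this vector to $\nu/2<W\leq\nu$. Then $\nu\geq N^{-5/3}/(2M_1^2)$. If $\nu>M^{-20}$, then $\|\sg^\nu\|_\Lambda\prec M^{20}\|\sg\|_1$. So assume $\nu\leq M^{-20}$.

Some leg carries a fraction at least $1/(2n)$ of $W$. It therefore suffices to fix a species $\alpha$ and a dyadic $K$ with $K^{z_\alpha}\leq\nu\prec K^{z_\alpha}$, and to show that
\begin{equation}\label{e.goal}
K^{z_\alpha/2}\|h\|\prec M^{81/4}\sigma+M^{-1/5}X,\qquad h(k)=\1_{\{K<|k|\leq2K\}}\,\hat a_\alpha(k)\sg^\nu .
\end{equation}
Here $\|h\|^2=\int\|h(k)\|^2dk$. The passage from $W$ to $\Lambda$ then costs a factor $CM_1^{1/2}=CM^{1/10}$. We are free to multiply $h(k)$ by a phase.

\smallskip
\emph{The test vector.} If $\alpha=\pm$, put $\mu=\alpha$ and $\omega=K^{3/2}$. If $\alpha=0$, put $\mu=+$ and $\omega=K$. Let $P=M\omega^{2/3}$. Then
\begin{equation}\label{e.scales}
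\nu\prec\omega,\qquad MK\leq P\leq M^{-7},\qquad KP^{1/2}=M^{-1/4}K^{z_\alpha/2}P^{3/4}.
\end{equation}
Take $\xi$ from Proposition~\ref{p.xi} with $\beta=P^{-1/2}$, in the species $\mu$. Apply the unitary dilation that multiplies momenta by $P$, and multiply the result by $P^{1/2}/R$. We keep the name $\xi$. Its kernels are now supported in an interval of length $CR/P$. The dilation multiplies $\cB$ by $P^{3/2}$.

For a vector $\zeta$ of species $\mu$ with $\zeta_0=0$, define $\zeta*h$ from the kernels
\begin{equation}\label{e.star}
\hat\zeta_j(k_1,\dots,k_j)\,h(k_1+\dots+k_j)
\end{equation}
by summing over all ways of assigning legs to $\zeta$. The legs of $h$ are called \emph{spectators}. This is an integral of Wick products, so annihilation operators obey the Leibniz rule. We take $f=\xi*h$.

If a function is supported in an interval of length $\ell$, then $\sup|\hat\zeta|^2\leq\ell\int|\hat\zeta|^2$. We call this Bernstein's inequality. Used in one leg, it bounds the squared norm of \eqref{e.star} by $C\ell\|\zeta\|^2\|h\|^2$.

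The sum over assignments costs only a factor $\prec1$ in all the estimates below. To see this, call a leg of species $\mu$ \emph{low} if $|k|\leq\nu^{2/3}$. All spectators of species $\mu$ are low, and at most two fail to be low after a vertex has acted. So an assignment is determined, up to $Cn'^2$ choices, by the set of low legs given to $\zeta$. If this set has size $l$, the sum of $n'^{-l}$ over assignments is at most $Cn'^2$. By Cauchy--Schwarz, it suffices to bound the squared unsymmetrized kernel with the weight $n'^l$.

By Bernstein's inequality, this weight costs a factor $1+Cn'\nu^{2/3}R/P\leq1+M^{-1/5}$ for each leg. It costs at most $n'$ for each of the boundedly many legs that we treat separately. The total cost is $\prec1$.

On the support of $f$, we have $|T|\prec M_1\omega\leq M^{-1}P^{3/2}$. Proposition~\ref{p.xi}(i) and Bernstein's inequality give
\[
\|f\|\prec\|h\|,\qquad\|f\|_\Lambda\prec\mathsf u:=P^{3/4}\|h\| .
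\]
When a weight sits on one leg of $\xi$, Bernstein's inequality is used in another leg. The only leg of $\xi_1$ has momentum of order $K$. Since $N^{-5/3}\prec P^{3/2}$, \eqref{e.trace} gives $\st(f)\prec\omega^{3/10}P^{3/10}\|h\|=M^{-9/20}\mathsf u$. So, by Lemma~\ref{l.boundary},
\begin{equation}\label{e.tested}
|\la\sg,\cA f\ra|\prec(\sigma+M^{-9/20}X)\mathsf u .
\end{equation}

\smallskip
\emph{The main term.} The vertex that merges both legs of $\xi_2$ into a leg of species $\alpha$ produces $\int\mathsf s(k)\hat a_\alpha^*(k)h(k)dk$. Up to the normalization of the Fourier transform,
\[
\mathsf s(k)=ik\,G^\alpha_{\mu\mu}\int e^{-ikx}\xi_2(x,x)dx .
\]
We have $G^\alpha_{\mu\mu}\neq0$ and $KR/P\leq M^{-1/4}$. So Proposition~\ref{p.xi}(ii) gives $|\mathsf s(k)|\geq KP^{1/2}/C$. With the right phase in $h$, this term contributes at least $KP^{1/2}\|h\|^2/C$ to $\la\sg,\cA f\ra$.

\smallskip
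\emph{The other terms.} We claim that each of them is $\prec(M^{20}\sigma+M^{-1/2}X)\mathsf u$. For the vertices that are not marginal, this follows as in Lemma~\ref{l.vertex}(a). Four cases remain.

(1) \emph{Transport, and marginal vertices acting only on spectators.} The weight on the side of $f$ involves only $|T|$ and spectator legs, so it is $\prec M^{-1}P^{3/2}$. By \eqref{e.cs}, the contribution is $\prec M^{-1/2}X\mathsf u$.

(2) \emph{Marginal vertices merging a spectator with a leg of $\xi$.} The momentum of the spectator lies in an interval of length $\prec P/M$. Using $k^2\leq C\Lambda_1\Lambda_2^{1/3}$, the contribution is
\[
\prec(P/M)^{1/2}\|\Lambda^{1/6}f\|X\prec M^{-1/2}X\mathsf u .
\]

(3) \emph{The vertex $\mu\leftrightarrow\mu\mu$ acting on $\xi$.} This gives $G^\mu_{\mu\mu}(\cB\xi)*h$. If $\alpha=\mu$, the degree one part of $\cB\xi$ is the main term. If $\alpha=0$, that part gives a vector of norm $\prec KP^{1/2}\|h\|$, by the bound on $v$ in (4) below. On its support $|T|\geq cK/2$, because $M_1\nu\ll K$. It therefore contributes
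\[
\prec(KP)^{1/2}X\|h\|\leq M^{-1/2}X\mathsf u .
\]

For the higher degrees we use Proposition~\ref{p.xi}(iv). In the term with $d$, put the derivative on $\sg$. After the rescaling, the contribution is
\[
\prec\|\sg\|_1\cdot\frac{P^{1/2}}R\cdot\frac{P^{3/2}}{P\beta}\cdot(\beta R)^{1/2}(R/P)^{1/2}\|h\|\prec\sigma\mathsf u .
\]
In the terms with $d_\pm$, let $q$ be the momentum of the leg created by $a^*$. We have $\omega+|q|^{3/2}\prec\Lambda$. For $\alpha=\pm$, this is because the legs of $\cB\xi$ have total momentum of order $K$. For $\alpha=0$, it is because $|T|\geq cK/2$. Use Proposition~\ref{p.xi}(iii), and Bernstein's inequality with $\ell\prec1/P$ in a leg of $d_\pm$. The contribution is
\[
\prec X\,\frac{P^{3/2}}R\Big(\int\frac{dq/P}{\omega+|q|^{3/2}}\Big)^{1/2}\|h\|\prec\frac{M^{1/4}}RX\mathsf u=M^{-1/2}X\mathsf u .
\]
The remainders are bounded in the same way, using only $\Lambda\geq\lambda$ and the fact that $\sg$ is a lattice vector.

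(4) \emph{The marginal vertex merging two legs of $\xi$ into a heat leg.} The heat leg has momentum $|k|\leq2|T_2|/c\prec M_1\omega$. For $\xi_2$ we also have $|k|>K$. This is impossible if $\alpha=\pm$, and belongs to the main term if $\alpha=0$.

Let $v(x)=a(x)^2\xi$. By Cauchy--Schwarz in the relative momentum of the two legs,
\[
\int\|v(x)\|^2dx\prec P^{-1/2}\Big\la\xi,\Big(P^{3/2}+\sum_i|k_i|^{3/2}\Big)\xi\Big\ra\prec P^2/R .
\]
For $\xi_j$ with $j\geq3$, use Bernstein's inequality in $x$ and in one remaining leg. The value of $T$ is affine in the total momentum of the remaining legs, with slope $\pm c$. So the integral of $(\lambda+|T|)^{-1}$ over that momentum is $\prec1$. As $|k|\leq P^{3/2}$, the contribution is
\[
\prec XP^{3/2}(R/P)(P^2/R)^{1/2}\|h\|=R^{1/2}P^{3/4}X\mathsf u\leq M^{-1/2}X\mathsf u .
\]

This proves the claim. Combining it with \eqref{e.tested}, we obtain
\[
KP^{1/2}\|h\|^2\prec(M^{20}\sigma+M^{-9/20}X)P^{3/4}\|h\| .
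\]
By \eqref{e.scales}, this is \eqref{e.goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.damp}]
Put $X_n=\|\sg_{\leq n}\|_\Lambda$. Only the region $\Lambda<\Lambda_0$ has not been treated. In each variable, the kernels of $\tilde g$ are supported on at most $3N$ sites. So a fixed fraction of their norm lies in $\{|k_1|\geq1/N\}$, and $\|\tilde g_{\leq n}\|\leq CN^{5/6}\|\tilde g_{\leq n}\|_\Lambda$. Hence, by \eqref{e.theta},
\[
\|\1_{\{\Lambda<\Lambda_0\}}\tilde g_{\leq n}\|_\Lambda\leq CM_1^{-1/2}(X_n+N^{-1/3}).
\]
From its definition, $\|\1_{\{\Lambda<\Lambda_0\}}\vartheta\|_\Lambda\leq C\Lambda_0^{1/5}=CM_1^{-1/5}N^{-1/3}$. Together with Lemmas~\ref{l.nonres} and \ref{l.res}, this yields
\[
X_n\prec M^{21}\sigma+M^{-1/50}\big(X_{n+n_0+1}+N^{-1/3}\big).
\]
By \eqref{e.rough}, $X_n\prec N^C$ with an exponent $C$ that does not depend on $n_1$. Choose $j$, independent of $N$, such that $M^{-j/50}N^C\leq N^{-1}$. Take $n_1\geq2+j(n_0+1)$, and iterate $j$ times from $n=2$.
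\end{proof}

\section{Upper bound}\label{s.up}

Inserting Proposition~\ref{p.damp} into \eqref{e.sigma} gives
\[
\sigma^2\prec M^{21}N^{-1/3}\sigma+N^{-2/3}.
\]
Thus $\sigma\prec M^{21}N^{-1/3}$, and $\kappa_N=N\sigma^2\prec N^{1/3+42\delta}$. Since $\delta$ is arbitrarily small, this is the upper bound in Theorem~\ref{t.main}.

\section{Lower bound}\label{s.low}

The temperature has to change by a fixed amount along the chain, and this forces $\|\sg\|_\Lambda$ to be large. Let $\mathsf v$ be the kernel of $\sg$ with a single heat leg. By Cauchy--Schwarz in Fourier space,
\begin{equation}\label{e.holder}
\begin{aligned}
|\mathsf v(x)-\mathsf v(y)|&\leq C\Big(\int\frac{|e^{ik(x-y)}-1|^2}{|k|^{5/3}}dk\Big)^{1/2}\|\sg_{\leq2}\|_\Lambda\\
&\leq C|x-y|^{1/3}\|\sg_{\leq2}\|_\Lambda .
\end{aligned}
\end{equation}
The vector $\tilde g$ vanishes at $-N$ and at $2N$. So $|\mathsf v(2N)-\mathsf v(-N)|\geq1/C$ by \eqref{e.theta}. Proposition~\ref{p.damp} now gives
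\[
N^{-1/3}\prec M^{21}\sigma+M^{-1/50}N^{-1/3}.
\]
The last term is absorbed for large $N$. Hence $N^{1/3-42\delta}\prec\kappa_N$. By \eqref{e.gk}, $\kappa_N$ is positive and finite for each $N$, so the proof of Theorem~\ref{t.main} is complete. \qed

\begin{remark}
The first order correction to the stationary density is $H+g(r,-p)$. Let $\mathcal T(x)$ be the resulting change in the mean energy at site $x$, for $1\leq x\leq N$. The upper bound and Proposition~\ref{p.damp} give $\|\tilde g_{\leq1}\|_\Lambda\prec N^{-1/3}$. As in \eqref{e.holder}, it follows that $|\mathcal T(x)-\mathcal T(y)|\prec(|x-y|/N)^{1/3}$. In particular, the energy profile has no jump of order one within distance $N^{1-\varepsilon}$ of the baths.
\end{remark}

\appendix

\section{Proof of \eqref{e.rough}}

We use a standard hypocoercivity argument, compare \cite{bfls}. Here $L$ is the closure of \eqref{e.L} on $C_c^\infty$. It is maximal dissipative, and $L^*$ is obtained by changing the sign of $A^N=\sum_{x=1}^NA_x$. This follows, as for other kinetic Fokker--Planck operators, from cutoffs in the energy and Friedrichs' mollification lemma. The exchange part is a bounded perturbation.

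Let $\EE u=0$ and $\mathsf D=\la u,-Lu\ra$. We can move $p_x$ to the site $0$ by at most $N$ exchanges, and use the Gaussian Poincar\'e inequality there. This gives $\|u-\EE_{p_x}u\|^2\leq CN\mathsf D$. If $\bar u$ is the average of $u$ over all momenta, then $\|u-\bar u\|^2\leq CN^2\mathsf D$.

For $v\in C_c^\infty$ depending only on the stretches, put
\[
F=\sum_{x=1}^N(p_x+\dots+p_N)\partial_{r_x}v,\qquad\mathcal Lv=\sum_{x=1}^N\big(\partial_{r_x}^2-V'(r_x)\partial_{r_x}\big)v .
\]
The average of $A^NF$ over the momenta is $\mathcal Lv$. The measure $e^{-V}dr$ satisfies a Poincar\'e inequality, and $V''\geq-C$. So Bochner's formula gives $\|\nabla v\|+\|\nabla^2v\|\leq C\|\mathcal Lv\|$. Thus $\|F\|$, $\|A^NF\|$ and the square root of the Dirichlet form of $F$ are at most $CN^C\|\mathcal Lv\|$. Consequently,
\[
|\la\bar u,\mathcal Lv\ra|\leq|\la u,A^NF\ra|+\|u-\bar u\|\|A^NF\|\leq CN^C(\|Lu\|+\mathsf D^{1/2})\|\mathcal Lv\| .
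\]
The functions $\mathcal Lv$ are dense among the centered functions of the stretches. So $\|u\|\leq CN^C(\|Lu\|+\mathsf D^{1/2})$. Since $\mathsf D\leq\|u\|\|Lu\|$, this proves \eqref{e.rough}. The same bound holds for $L^*$, so $L$ is invertible on centered functions for every $N$.

\end{document}
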